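\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\BH}{\mathbb H}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fd}{\mathfrak d}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sD}{\mathsf D}
\newcommand{\bT}{\mathbf T}
\newcommand{\Lu}{L(\tfrac12,u)}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\renewcommand{\Re}{\operatorname{Re}}
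\renewcommand{\Im}{\operatorname{Im}}

\title[$L^6$-norm bounds for arithmetic eigenfunctions]{$L^6$-norm bounds for arithmetic eigenfunctions via local mass estimates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider the compact hyperbolic surface $X$ attached to a maximal order in an indefinite rational quaternion division algebra. We prove that every $L^2$-normalized Hecke--Maass form $\psi$ on $X$ with large spectral parameter $\la$ satisfies $\|\psi\|_{L^6(X)}\lesssim_\e\la^{\frac8{99}+\e}$. The exponent is less than half of Sogge's $\frac16$, and improves the exponent $\frac5{36}$ of Hou and Huang. Refined decoupling reduces the problem to the distribution of the $L^2$ mass of $\psi$ at scale $\la^{-2/3}$. We control this distribution with ternary theta functions, and use no amplifier.
\end{abstract}

\maketitle

\section{Introduction}

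Fix an indefinite quaternion division algebra $D$ over $\mathbb Q$ and a maximal order $R\subset D$. The elements of $R$ of reduced norm one form a cocompact lattice $\Gamma\subset\SL(2,\R)$, and we put $X=\Gamma\backslash\BH$. Throughout, $\psi$ is a real Hecke--Maass form on $X$ with $\|\psi\|_{L^2(X)}=1$ and $\Delta\psi+(\frac14+\la^2)\psi=0$, where $\la$ is large. Our aim is to bound its $L^6$-norm.

\subsection{\texorpdfstring{$L^q$}{Lq}-norms of Laplace eigenfunctions}
On any compact surface, Sogge \cite{Sog88} proved that a normalized eigenfunction of frequency $\la$ has $L^6$-norm $O(\la^{1/6})$. This is sharp on the round sphere. The exponent $q=6$ is critical: his bounds for the other $q$ follow from it by interpolation, and it is the only exponent that detects concentration both at points and along geodesics. Hezari and Rivi\`ere \cite{HR16} and Sogge \cite{Sog16} showed that the bound improves when the $L^2$ mass of the eigenfunction is small on every small ball. We shall use a version of this principle that allows some balls to be heavy.

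\subsection{\texorpdfstring{$L^q$}{Lq}-norms of Hecke--Maass forms}
Iwaniec and Sarnak \cite{IS95} used amplification to prove $\|\psi\|_{L^\infty(X)}\lesssim_\e\la^{\frac5{12}+\e}$, and conjectured that all $L^q$-norms of $\psi$ are $O_\e(\la^\e)$. Marshall \cite{Mar16} obtained power savings for $2<q<6$. Humphries and Khan \cite{HK25} proved $\|\psi\|_{L^4(X)}\lesssim_\e\la^{\frac3{152}+\e}$, which gives the exponent $\frac{26}{171}$ for $q=6$. On the modular surface, the conjecture for $q\le4$ is a theorem of Ki \cite{Ki23}, and Zhu \cite{Zhu26} has found the asymptotics of the fourth moment. The work closest to ours is that of Hou and Huang \cite{HH26}, who combined amplification with microlocal Kakeya--Nikodym estimates to show
\[
\|\psi\|_{L^6(X)}\lesssim_\e\la^{\frac5{36}+\e}.
\]
We lower the exponent from $\frac5{36}=0.1388\ldots$ to $\frac8{99}=0.0808\ldots$

\begin{theorem}\label{main}
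Every $L^2$-normalized Hecke--Maass form $\psi$ on $X$ with spectral parameter $\la\ge1$ satisfies
\[
\|\psi\|_{L^6(X)}\lesssim_\e\la^{\frac8{99}+\e}.
\]
\end{theorem}

Bernstein's inequality gives $\|\psi\|_\infty\lesssim\la^{1/3}\|\psi\|_6$, so no exponent below $\frac1{12}$ can be reached without improving the sup-norm bound of \cite{IS95}. Our proof yields $\|\psi\|_\infty\lesssim_\e\la^{\frac9{22}+\e}$ along the way, see \eqref{masssup}. Hence $\|\psi\|_q\lesssim_\e\la^{\frac9{22}-\frac{65}{33q}+\e}$ for $q\ge6$. We do not reach the conjectured bound $\|\psi\|_6\lesssim_\e\la^\e$, which would imply the sup-norm exponent $\frac13$.

\subsection{Proof strategy}
Let $\psi_k$, $k\in\Z$, be the unit vector of weight $2k$ in the representation generated by $\psi$, and put
\[
\fm(z,M)=\sum_{|k|\le M}|\psi_k(z)|^2.
\]
One may think of $M^{-1}\fm(z,M)$ as the average of $|\psi|^2$ over the ball $B(z,M/\la)$. Fix a small $\delta>0$ and set
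\[
\ell=\lceil\la^{1/3}\rceil^{-1},\qquad M_0=\la^\delta\ell^{-1}.
\]
We write $A\lessapprox B$ if $A\lesssim_\delta\la^{C\delta}B$ for an absolute constant $C$. A \emph{mass density} for $\psi$ is a continuous function $\mu$ on $X$ with
\[
\mu(z)\gtrsim1+M_0^{-1}\fm(z,M_0),\qquad\int_X\mu\lesssim1.
\]
Let $\mu^*(z)$ be the largest average of $\mu$ over a ball $B(z,r)$ with $\ell^2\le r\le1$. Fix a compact fundamental domain $\cD\subset\BH$. The \emph{content} of $Y\subset\cD$ is
\[
\cC(Y)=\inf\Big\{\sum_i(\ell r_i+r_i^2):\ Y\subset\bigcup_iB(z_i,r_i),\ \ell^2\le r_i\le5\Big\}.
\]
The first step of the proof uses no arithmetic.

\begin{theorem}\label{reduction}
Let $\mu$ be a mass density for $\psi$ and let $H\ge1$. If $Y\subset\cD$ is measurable and $\mu^*\le H$ on $Y$, then
\[
\int_Y|\psi|^6\lessapprox\min\big(H^2,\ H^3\cC(Y)\big).
\]
\end{theorem}

The arithmetic input consists of two local mass estimates.

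\begin{theorem}\label{mass}
The Hecke--Maass form $\psi$ has a mass density $\mu$ such that
\begin{equation}\label{content}
\cC(\{z\in\cD:\mu^*(z)\ge H\})\lessapprox H^{-2}+\la^{\frac23}H^{-4}+\la^{\frac53}H^{-8}
\end{equation}
for all $H\ge1$, and
\begin{equation}\label{supmu}
\|\mu\|_{L^\infty(X)}\lessapprox\la^{\frac{16}{33}}.
\end{equation}
\end{theorem}

Both estimates come from Proposition \ref{theta}. It bounds the correlation of a sum $\sum_kc_k|\psi_k|^2$ with a test function $F$ by a weighted sum of $\Lu|\langle F,u\rangle|^2$ over Hecke--Maass forms $u$. This sum no longer involves the Hecke eigenvalues of $\psi$. The approximate functional equation for $\Lu$ turns it into a smoothly weighted sum over the whole lattice $R$. For \eqref{content} we estimate the lattice sum by the geometry of numbers. For \eqref{supmu} we use forms $u$ with spectral parameter near $2\la$, and find cancellation along the cosets of $\Z$ in $R$.

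Several of these ideas have precedents. The factorization of the quaternionic theta kernel into a unary and a ternary theta function, followed by the Rallis inner product formula, is taken from Nelson's work on quantum variance \cite{Nel17}. He also used pointwise bounds for unary theta functions in \cite{Nel20}. Through the triple product formula, our two applications of Proposition \ref{theta} correspond to first moment bounds for $L(\frac12,\operatorname{ad}\psi\times u)$, of the kind found in level one in \cite{HK25} and \cite{BKY13}. Theta functions replace the amplifier in the level aspect in \cite{KNS24}, and mass on shrinking balls was studied under the Lindel\"of hypothesis in \cite{You16}.

\begin{proof}[Proof of Theorem \ref{main}]
Divide $\cD$ into the set where $\mu^*\le2$ and the sets where $H<\mu^*\le2H$, for $H=2,4,\dots$. By Theorem \ref{reduction}, the first set contributes $\lessapprox1$ to $\|\psi\|_6^6$. By Theorem \ref{reduction} and \eqref{content}, each of the others contributes
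\[
\lessapprox H+\min(H^2,\la^{\frac23}H^{-1})+\min(H^2,\la^{\frac53}H^{-5})\le H+\la^{\frac49}+\la^{\frac{10}{21}}.
\]
By \eqref{supmu}, only $H\lessapprox\la^{16/33}$ occur. Since $\frac49<\frac{10}{21}<\frac{16}{33}$, we get $\|\psi\|_6^6\lessapprox\la^{16/33}$. Now take $\delta$ small.
\end{proof}

A nonempty set has content at least $\ell^3$, so \eqref{content} alone forces $\mu^*\lessapprox\la^{1/2}$. Thus the exponent $\frac1{12}$ follows without \eqref{supmu}.

\subsection{Notation}
We write $A\lesssim B$ or $A=O(B)$ for $|A|\le CB$, and $A\sim B$ for $A\lesssim B\lesssim A$. Constants may depend on $X$, on $\delta$ and $\e$, and on fixed cutoff functions. A quantity is \emph{negligible} if it is $O_j(\la^{-j})$ for every $j$. We put $e(x)=e^{2\pi ix}$ and $\hat f(y)=\int f(x)e^{-ixy}dx$. The circle carries the measure $d\theta/2\pi$, and $e_k(\theta)=e^{ik\theta}$. Hyperbolic distance is denoted by $d$.

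\section{Reduction to local mass estimates}

\subsection{The circle model}
By the Cayley transform we identify $\BH$ with the unit disc, with origin $o$, and $D_\infty=D\otimes\R$ with the algebra of matrices
\[
x=(\alpha,\beta)=\begin{pmatrix}\alpha&\beta\\\bar\beta&\bar\alpha\end{pmatrix},\qquad n(x)=\det x=|\alpha|^2-|\beta|^2.
\]
Let $G=G^+$ and $G^-$ be the components of $\PGL(2,\R)=D_\infty^\times/\R^\times$ on which $n>0$ and $n<0$. Let $K=\{\beta=0\}$. The element $h_z=(1,z)\in G$ maps $o$ to $z$. For real $t$, the formula
\begin{equation}\label{model}
\pi_t(x)v(\theta)=\Big(\frac{|n(x)|}{|\zeta|^2}\Big)^{\frac12+it}v(\theta+2\arg\zeta),\qquad\zeta=\alpha+\bar\beta e^{-i\theta},
\end{equation}
defines the unitary principal series on $L^2(S^1)$. Its spherical function is $\varphi_t(x)=\langle\pi_t(x)e_0,e_0\rangle$, which is entire in $t$ and depends only on $d(o,xo)$. Let $E$ be the left-invariant vector field $Ef(g)=-\partial_zf(gh_z)|_{z=0}$, and let $\bar E$ be its complex conjugate. Differentiating \eqref{model} gives
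\begin{equation}\label{raising}
\pi_t(E)e_k=(\tfrac12+it+k)e_{k+1},\qquad\pi_t(\bar E)e_k=(\tfrac12+it-k)e_{k-1}.
\end{equation}
On right $K$-invariant functions we have $\Delta=\bar EE$.

Write $\pi=\pi_\la$. There is a $G$-equivariant isometry $\iota:\pi\to L^2(\Gamma\backslash G)$ with $\iota(e_0)=\psi$, and we put $\psi_k=\iota(e_k)$. The Sobolev inequality gives the crude bound
\begin{equation}\label{crude}
\|\psi_k\|_\infty\lesssim(\la+|k|)^2,
\end{equation}
which we use without comment to discard rapidly decaying tails.

\subsection{Wave packet decomposition}
Fix $g\in G$ and consider $\psi(gz)$ for $|z|\le10\ell$. We have $\pi(h_z)e_0=P(z,\cdot)^{1/2+i\la}$, where $P(z,\theta)=(1-|z|^2)/|1+ze^{i\theta}|^2$. If $ze^{i\theta}=y_1+iy_2$, then
\begin{equation}\label{poisson}
\log P=-2y_1-2y_2^2+O(|z|^3),\qquad\partial_\theta\log P=2y_2+O(|z|^2).
\end{equation}
Choose real functions $\chi_j$ on the circle with $\sum_j\chi_j^2=1$, each smooth at scale $\ell$ and supported in the arc of length $2\pi\ell$ centered at $\theta_j=\pi\ell j$. The functions $\ell^{-1/2}\chi_je_k$, for $k\in\ell^{-1}\Z$, form a Parseval frame. We label the pair $(j,k)$ by the tube
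\[
\bT=\big\{|z|\le10\ell:\ |\Im(ze^{i\theta_j})-k/2\la|\le\la^{\delta/2}\ell^2\big\},
\]
and write $v_\bT=\ell^{-1/2}\chi_je_k$. The tube of ten times the width is $10\bT$. Then
\[
\psi(gz)=\sum_\bT c_\bT\phi_\bT(z),\qquad c_\bT=\iota(v_\bT)(g),\qquad\phi_\bT(z)=\langle\pi(h_z)e_0,v_\bT\rangle.
\]

Clearly $|\phi_\bT|\lesssim\ell^{1/2}$. The phase $\la\log P-k\theta$ has $\theta$-derivative $2\la\Im(ze^{i\theta_j})-k+O(\ell^{-1})$ on the support of $\chi_j$, and its higher derivatives are $O(\ell^{-2})$. Hence $\phi_\bT$ is negligible outside $\bT$, and decays rapidly in $k$. By \eqref{poisson}, $P^{1/2+i\la}$ is $e^{-2i\la y_1}$ times a function that is smooth at scale $\ell$ in $y_1$ and $\ell^2$ in $y_2$. So after a smooth cutoff at scale $\ell$, the Euclidean Fourier transform of $\phi_\bT$ is negligible outside the $\la^\delta$-dilate of an $\ell^{-1}\times\ell^{-2}$ box. This box is tangent to the circle of radius $2\la$ and dual to $\bT$. Thus, after dilation by $2\la$, the $\phi_\bT$ are Euclidean wave packets at scale $Q\sim\ell^{-2}$.

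We use the refined decoupling theorem of Guth, Iosevich, Ou and Wang \cite[Theorem 4.2]{GIOW20}, found independently by Du and Zhang. Divide the $Q^{-1}$-neighborhood of the unit circle into $Q^{-1/2}\times Q^{-1}$ caps. For each cap, take boundedly overlapping dual $Q^{1/2}\times Q$ tubes in a ball of radius $Q$. Let $\mathbb W$ be a set of these tubes, and let each $f_\bT$ be essentially supported in $\bT$, with Fourier transform essentially supported in the cap of $\bT$. If $Y'$ is a union of $Q^{1/2}$-squares, each meeting at most $N$ tubes of $\mathbb W$, then
\begin{equation}\label{decoupling}
\int_{Y'}\Big|\sum_{\bT\in\mathbb W}f_\bT\Big|^6\lesssim_\e Q^\e N^2\sum_{\bT\in\mathbb W}\|f_\bT\|_6^6.
\end{equation}
In \cite{GIOW20} the norms $\|f_\bT\|_6$ are assumed comparable, which one arranges by dyadic decomposition. Enlarging the caps and tubes by $\la^\delta$ costs a factor $\la^{O(\delta)}$.

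\begin{lemma}\label{bessel}
If $|z|\le3\ell$ and $\ell^2\le r\le5\ell$, then
\[
\sum_{\bT\cap B(z,r)\ne\emptyset}|c_\bT|^2\lessapprox\frac1{r\ell^3}\int_{B(gz,2r)}\mu.
\]
\end{lemma}

\begin{proof}
Fix $|z'|\le10\ell$. Let $\Sigma=\sum|c_\bT|^2$ and $v=\sum\bar c_\bT v_\bT$, both sums being over the tubes with $z'\in10\bT$. The frame property gives $\|v\|^2\le\Sigma$, and
\[
\Sigma=\iota(v)(g)=\sum_{k'}\langle v,\pi(h_{z'})e_{k'}\rangle\,\psi_{k'}(gh_{z'}).
\]
In the integral $\langle v_\bT,\pi(h_{z'})e_{k'}\rangle$, the phase has derivative $-k'(1+O(\ell))+O(\la^{\delta/2}\ell^{-1})$. For $|k'|>M_0$ the integral is therefore $O_j((\ell|k'|)^{-j})$ for all $j$. By Cauchy--Schwarz,
\[
\Sigma\lesssim\fm(gz',M_0)+1\lesssim M_0\,\mu(gz').
\]
Now integrate over $z'\in B(z,2r)$. If $\bT$ meets $B(z,r)$, then $10\bT\cap B(z,2r)$ has area $\gtrsim r\ell^2$.
\end{proof}

\subsection{Proof of Theorem \ref{reduction}}
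Cover $\cD$ by boundedly overlapping balls $B=g\cdot\{|z|\le\ell\}$, and use the coordinate $z$ on each. Let $\mathbb W_B$ be the set of tubes that meet $Y\cap B$. The other tubes contribute negligibly on $Y\cap B$. If the ball in Lemma \ref{bessel} is centered at a point of $Y$, the bound there is $\lessapprox Hr\ell^{-3}$. In particular, an $\ell^2$-square that meets $Y\cap B$ meets $\lessapprox H\ell^{-1}c^{-2}$ tubes with $|c_\bT|\sim c$. For such tubes $\|c_\bT\phi_\bT\|_6^6\lessapprox c^6\ell^6$. We apply \eqref{decoupling} to each of the $O(\log\la)$ relevant dyadic values of $c$, and obtain
\begin{equation}\label{localL6}
\int_{Y\cap B}|\psi|^6\lessapprox H^2\ell^4\sum_{\bT\in\mathbb W_B}|c_\bT|^2+\la^{-10}.
\end{equation}
By Lemma \ref{bessel} with $r\sim\ell$, the sum of \eqref{localL6} over all $B$ is $\lessapprox H^2\int_X\mu\lesssim H^2$.

Next, cover $Y$ by balls of radii $r_i$ as in the definition of $\cC(Y)$. After doubling the radii, we may center them in $Y$. A ball with $r_i\le\ell$ meets $O(1)$ balls $B$, and the tubes meeting it contribute $\lessapprox H^3\ell r_i$ to \eqref{localL6}. A ball with $r_i>\ell$ meets $O(r_i^2\ell^{-2})$ balls $B$, and each $B$ that meets $Y$ contributes $\lessapprox H^3\ell^2$. The total is $\lessapprox H^3\sum_i(\ell r_i+r_i^2)$. \qed

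\section{Improved local mass estimates}

In this section we prove Theorem \ref{mass}, apart from two estimates for sums over $R$, which are left to Section \ref{counting}.

\subsection{Hecke--Maass forms and their \texorpdfstring{$L$}{L}-functions}
Let $\fd$ be the reduced discriminant of $D$, which is squarefree. For $n\ne0$, let $R(n)$ be the set of elements of $R$ of reduced norm $n$. Those of negative norm act on $\BH$ by orientation-reversing isometries, and $R(-1)\neq\emptyset$. The operators
\[
T_nf(z)=|n|^{-1/2}\sum_{\gamma\in R(1)\backslash R(n)}f(\gamma z)
\]
are self-adjoint and satisfy
\begin{equation}\label{hecke}
T_mT_n=\sum_{j\mid(m,n),\ (j,\fd)=1}T_{mn/j^2}.
\end{equation}
The letter $u$ runs over a real orthonormal basis of nonconstant joint eigenfunctions on $X$, with spectral parameters $t_u$ and Hecke eigenvalues $\la_u(n)$. By the Jacquet--Langlands correspondence and strong multiplicity one, we may take $\psi$ to be one of them. Moreover, each $L(s,u)=\sum_{n\ge1}\la_u(n)n^{-s}$ is the $L$-function of a Maass newform of level $\fd$. We shall use the bounds
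\begin{equation}\label{standard}
\Lu\ge0,\qquad\sum_{1\le n\le x}\la_\psi(n)^2\lesssim_\e\la^\e x,\qquad\varrho:=\lim_{x\to\infty}\frac1x\sum_{1\le n\le x}\la_\psi(n)^2\gtrsim_\e\la^{-\e},
\end{equation}
for which see \cite{Guo96}, \cite{Iwa90} and \cite{HL94} respectively.

Fix a smooth compactly supported $W$ that equals $1$ near $0$. For $S/2\le t_u\le4S$ and $1\le Z\le S^2$, the approximate functional equation (see \cite[\S5.2]{IK04}) can be written as
\begin{equation}\label{afe}
\Lu=\sum_{n\ge1}\frac{\la_u(n)}{\sqrt n}W\Big(\frac nZ\Big)+\sum_{0<|n|\le S^{2+\e}/Z}\frac{\la_u(n)}{\sqrt{|n|}}W_n(t_u)+O(S^{-100}).
\end{equation}
Here $W_n$ does not depend on $u$, and $W_n^{(j)}(t)\lesssim_jS^{\e-j}$ by Stirling's formula. Indeed, the gamma factor depends only on $t_u$ and the parity $\la_u(-1)$, and the root number is a fixed multiple of $\la_u(-\fd)$. The parity and the root number have been absorbed into the second sum using \eqref{hecke}.

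\subsection{An inequality from theta functions}
Write $x\in D_\infty$ as $x_0+\xi$, where $x_0\in\R$ and $\xi=(ix_1,\beta)$ lies in the trace zero subspace $D_\infty^0$. Then $n(x)=x_0^2+n(\xi)$. If $\Phi\in C_0^\infty(\{n>0\})$ is invariant under conjugation by $K$, we define a function on $X$ by
\begin{equation}\label{kernel}
\cK_\Phi(g)=\int\frac{\Phi(x)}{\sqrt{n(x)}}\sum_k\psi_k(gx)\overline{\psi_k(g)}\,dx=\sum_kc_k|\psi_k(g)|^2,
\end{equation}
where the integral is taken termwise and
\[
c_k=\int\Phi(x)n(x)^{-1/2}\langle\pi(x)e_k,e_k\rangle\,dx.
\]
For a Schwartz function $\phi$ on $D_\infty^0$, put
\[
\cI(\phi,t)=\sum_\pm\Big|\int_{G^\pm}\langle\Ad(h)\phi,\phi\rangle\varphi_t(h)\,dh\Big|.
\]
We have $\langle\Ad(h)\phi_1,\phi_2\rangle\lesssim e^{-d(o,ho)}$, with a constant given by fixed Schwartz seminorms. Because $X$ has a spectral gap, the integrals converge absolutely at $t=t_u$, uniformly in $u$.

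\begin{proposition}\label{theta}
Let $\Phi(x_0+\xi)=\chi((x_0-c)/\eta)\phi(\xi)$, where $c\in\R$, $\eta>0$, $\chi\in C_0^\infty(-2,2)$, and $\phi\in C_0^\infty(D_\infty^0)$ is invariant under conjugation by $K$. Suppose that $n$ maps the support of $\Phi$ into an interval $J\subset[\frac12,2]$. Then, for every smooth $F$ on $X$ of mean zero,
\[
|\langle\cK_\Phi,F\rangle|^2\lesssim_\e\la^\e\|\chi\|_{C^3}^2\,\eta\,|J|\sum_u\Lu\,\cI(\phi,t_u)\,|\langle F,u\rangle|^2.
\]
\end{proposition}

\begin{proof}
We may assume that $F$ is a finite linear combination of the $u$, and that $\|\chi\|_{C^3}=1$. We study
\[
\Sigma_N=\int_{\Gamma\backslash G}\overline{F(g)}\sum_{\gamma\in R}\la_\psi(n(\gamma))\,\Phi\big(g^{-1}\gamma g/\sqrt N\big)\,dg
\]
as $N\to\infty$, with all other data fixed.

\emph{Step 1: the limit.} Put $f_y(h)=\Phi(\sqrt y\,h)$ for $h\in\SL(2,\R)$. With a suitable Haar measure, the pretrace formula reads
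\[
\sum_{\gamma\in R(n)}\Phi\big(g^{-1}\gamma g/\sqrt N\big)=\sqrt n\sum_\sigma\la_\sigma(n)\sum_v(\sigma(f_{n/N})v)(g)\,\overline{v(g)}.
\]
Here $\sigma$ runs over the automorphic representations in $L^2(\Gamma\backslash G)$, and $v$ over an orthonormal basis of weight vectors. The inner sum is smooth and compactly supported in $n/N$, and decays rapidly in $\sigma$. Multiply by $N^{-3/2}\la_\psi(n)$ and sum over $n$. By Rankin--Selberg theory and dominated convergence, the infinite-dimensional $\sigma$ not containing $\psi$ contribute $o(1)$. For the trivial representation, $\sum\sqrt n\la_\sigma(n)\la_\psi(n)n^{-s}$ equals $L(s,\psi)L(s-1,\psi)/\zeta(2s-1)$ up to Euler factors at $\fd$. This is holomorphic for $\Re s>1$, so the contribution is again $o(1)$. The representation of $\psi$ gives $\varrho\int\sqrt y\sum_k(\pi(f_y)\psi_k)\bar\psi_k\,dy$ in the limit. In the coordinates $x=\sqrt y\,h$, the measure $dx$ is a multiple of $y\,dy\,dh$. Therefore
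\begin{equation}\label{limit}
\lim_{N\to\infty}N^{-3/2}\Sigma_N=C_X\,\varrho\,\langle\cK_\Phi,F\rangle
\end{equation}
with a constant $C_X>0$.

\emph{Step 2: separating the trace.} We have $R=\bigsqcup_{j=0,1}(\Z+\frac j2)\oplus R_j$, where $R_j$ consists of the trace zero parts of the elements of $R$ with trace congruent to $j$ modulo $2$. Choose $w\in C_0^\infty(0,\infty)$ with $w=1$ on $J$ and $\|w\|_2^2\le2|J|$. Put
\begin{gather*}
S(x)=\sum_{n\ge1}\la_\psi(n)w\Big(\frac nN\Big)e(nx),\qquad\vartheta_j(x)=\sum_{m\in\Z+j/2}\chi\Big(\frac{m-c\sqrt N}{\eta\sqrt N}\Big)e(m^2x),\\
\Theta_j(x)=\int_{\Gamma\backslash G}\overline{F(g)}\sum_{\xi\in R_j}\phi\big(g^{-1}\xi g/\sqrt N\big)e(n(\xi)x)\,dg.
\end{gather*}
Then $\Sigma_N=\sum_j\int_0^1\bar S\vartheta_j\Theta_j\,dx$. By Cauchy--Schwarz, \eqref{limit} and \eqref{standard}, it suffices to prove
\begin{align}
\limsup_{N\to\infty}N^{-3/2}\int_0^1|S\vartheta_j|^2dx&\lesssim\la^\e\eta|J|,\label{unary}\\
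\limsup_{N\to\infty}N^{-3/2}\int_0^1|\Theta_j|^2dx&\lesssim\sum_u\Lu\,\cI(\phi,t_u)|\langle F,u\rangle|^2.\label{ternary}
\end{align}

\emph{Step 3: proof of \eqref{unary}.} In this step we use real matrices. Write $g_{x,y}=\left(\begin{smallmatrix}y&x\\0&1\end{smallmatrix}\right)$ and $\hgt(g)=\max_{\gamma\in\SL(2,\Z)}\Im(\gamma gi)$. Let $U=\eta\sqrt N$. Expanding the square, writing $a$ for the difference of the two variables, and applying Poisson summation in $m$, we get
\[
|\vartheta_j(x)|^2\lesssim U\sum_{a,a'\in\Z}\big(1+|a|/U+U|2ax-a'|\big)^{-3}\lesssim U\hgt(g_{x,U^{-2}})^{1/2},
\]
uniformly in $c$. The last step holds because the shortest nonzero vector of the unimodular lattice $\{(a/U,U(ax-a'))\}$ has length $\hgt(g_{x,U^{-2}})^{-1/2}$.

The Kirillov model contains $C_0^\infty(\R^\times)$. So the Jacquet--Langlands transfer of $\psi$ contains a smooth cusp form $\Psi$ on $\Gamma_0(\fd)\backslash G$, new at all finite places, with
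\[
\Psi(g)=\sum_{n\ne0}\frac{\la_\psi(|n|)}{\sqrt{|n|}}\mathcal W(g_{0,n}g),\qquad\mathcal W(g_{0,y})=|y|^{1/2}w(\eta^2y).
\]
Then $S(x)=U\Psi(g_{x,U^{-2}})$. Long closed horocycles equidistribute in $\Gamma_0(\fd)\backslash G$ by \cite{Sar81}. Hence the left side of \eqref{unary} is $\lesssim\eta^3\int|\Psi|^2\hgt^{1/2}$.

Since $\fd$ is squarefree, the Atkin--Lehner involutions permute the cusps transitively. They preserve $|\Psi|$ and change $\hgt$ by bounded factors. We may therefore integrate over a single Siegel set at $\infty$. Parseval's identity and \eqref{standard} give
\begin{align*}
\int|\Psi|^2\hgt^{1/2}&\lesssim\int_K\int_{y\gtrsim1}\sum_{n\ne0}\frac{\la_\psi(|n|)^2}{|n|}|\mathcal W(g_{0,ny}k)|^2\frac{dy}{y^{3/2}}\,dk\\
&\lesssim\int_K\int_{\R^\times}|\mathcal W(g_{0,y}k)|^2\sum_{1\le n\lesssim|y|}\frac{\la_\psi(n)^2}{\sqrt{n|y|}}\,\frac{dy}{|y|}\,dk\lesssim\la^\e\eta^{-2}|J|.
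\end{align*}
In the last step we used that $\int|\mathcal W(g_{0,y}k)|^2dy/|y|$ is independent of $k$, by unitarity. This proves \eqref{unary}.

\emph{Step 4: proof of \eqref{ternary}.} By strong approximation, $\Gamma\backslash G$ is the adelic quotient of $PD^\times$ at level $\widehat R^\times$. Thus $N^{-3/4}\Theta_j(x)$ is the value, on the closed horocycle of height $1/N$, of the ternary theta lift of $\bar F$ to the metaplectic group. The Schwartz function is $\phi$ at infinity, and the indicator function of the closure of $R_j$ at the finite places. The lift is cuspidal \cite{Wal80}, and its level is fixed. By \cite{Sar81} again, the left side of \eqref{ternary} is a constant times its squared Petersson norm.

We now apply the Rallis inner product formula, in the form given in \cite[\S3.7.2]{Nel17}. It states that lifts from distinct automorphic representations are orthogonal, and that the lift of $u$ by $\bigotimes_v\phi_v$ has squared norm
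\[
C\,L^{(2\fd)}(\tfrac12,u)\prod_{v\mid2\fd\infty}\int_{PD_v^\times}\langle\Ad(h)\phi_v,\phi_v\rangle\langle hu_v,u_v\rangle\,dh.
\]
Here $C$ is independent of $u$, the $u_v$ are unit vectors, and the superscript removes the Euler factors at $2\fd$. Those factors are $\sim1$, and the integrals at the finite places are $O(1)$, by any nontrivial bound towards the Ramanujan conjecture. At infinity, $\langle hu_v,u_v\rangle$ equals $\varphi_{t_u}(h)$ up to a sign on each component. This proves \eqref{ternary}.
\end{proof}

\subsection{Construction of the mass density}
Fix a nonzero $\chi_0\in C_0^\infty(1,2)$ with $\chi_0\ge0$. Fix an even $\chi_1\in C_0^\infty(\R)$ with $\hat\chi_1\ge0$ everywhere and $\hat\chi_1\ge1$ on $[-1,1]$. With $\tau=|\beta/\alpha|$, put
\[
\Phi(\alpha,\beta)=\chi_0\Big(\frac{|\alpha|-1}{\ell^2}\Big)\chi_1(2M_0\arg\alpha)\,\chi_0\Big(\frac\tau\ell\Big)\Big(\frac{1+\tau}{1-\tau}\Big)^{i\la}.
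\]
By \eqref{model} and polar coordinates, the coefficients in \eqref{kernel} are
\[
c_k=(C+o(1))\frac{\ell^2}{M_0}\hat\chi_1\Big(\frac k{M_0}\Big)\iint\chi_0\Big(\frac\tau\ell\Big)\frac{(1+\tau)^{2i\la}}{|1+\tau e^{i\theta}|^{1+2i\la}}\,e^{2ik\arg(1+\tau e^{i\theta})}\,\tau\,d\theta\,d\tau
\]
with $C>0$. Let $|k|\le\la^\delta M_0$. Then the last exponential is smooth in $\theta$ at scale $\la^{-2\delta}$, and we apply stationary phase in $\theta$ with large parameter $\la\ell\sim\ell^{-2}$. The critical point $\theta=\pi$ contributes negligibly, because the phase there oscillates in $\tau$. At $\theta=0$ the phase vanishes. Hence
\[
c_k=(C'+o(1))\,\ell^5M_0^{-1}\hat\chi_1(k/M_0),\qquad C'\ne0,
\]
uniformly in this range. Larger $k$ contribute negligibly. It follows that
\[
\mu=1+\Re\big(\cK_\Phi/(C'\ell^5)\big)
\]
is a mass density, and that
\begin{equation}\label{muupper}
\mu(z)\lesssim1+M_0^{-1}\fm(z,\la^\delta M_0).
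\end{equation}

\begin{proposition}\label{mucorr}
For every smooth $F$ on $X$ of mean zero,
\[
|\langle\mu,F\rangle|^2\lessapprox\ell^{-1}\sum_u\Big(\frac1{1+|t_u|}+\frac1\la\Big)\Lu\,|\langle F,u\rangle|^2.
\]
\end{proposition}

\begin{proof}
Since $\la\ell^3\sim1$, we can write
\[
\Phi=e^{2i\la|\beta|}\,a\big((x_0-1)/\ell^2,\ M_0x_1,\ |\beta|/\ell\big),
\]
with $a$ in a bounded subset of $C_0^\infty(\R^2\times(0,\infty))$. Expand $a$ in a Fourier series in its first variable, and multiply by a fixed cutoff in that variable. This expresses $\Phi$ as a rapidly convergent sum of functions to which Proposition \ref{theta} applies. They have $\eta\sim|J|\sim\ell^2$ and $\phi=e^{2i\la|\beta|}a'(M_0x_1,|\beta|/\ell)$, with $a'$ in a bounded set. In view of the factor $\ell^{-5}$ in $\mu$, it suffices to prove
\begin{equation}\label{Ibound}
\cI(\phi,t_u)\lessapprox\ell^5\big((1+|t_u|)^{-1}+\la^{-1}\big).
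\end{equation}

The Fourier transform with respect to the form $n$ is unitary and commutes with $\Ad(h)$, so we may replace $\phi$ by its transform. Up to a negligible Schwartz function, the transform is supported where $|\beta|\sim\la$ and $|x_1|\lessapprox\ell^{-1}$. Write such a vector as $\xi=r(i\sinh\rho,e^{i\theta}\cosh\rho)$, so that $|\rho|\lessapprox\ell^2$. Its stabilizer in $G$ is the group of translations along a geodesic at distance $|\rho|$ from $o$. For $K$-invariant $\phi_1,\phi_2$ with this support, unfolding gives
\[
\int_G\langle\Ad(h)\phi_1,\phi_2\rangle\varphi_t(h)\,dh=C\iiint\phi_1(r,\rho)\overline{\phi_2(r,\rho')}J_t(\rho,\rho')\cosh\rho\cosh\rho'\,r^2\,d\rho\,d\rho'\,dr,
\]
where
\[
J_t(\rho,\rho')=\int_\R\varphi_t(y(v))\,dv,\qquad\cosh y(v)=\cosh\rho\cosh\rho'\cosh v-\sinh\rho\sinh\rho'.
\]

We claim that $J_{t_u}\lesssim(1+|t_u|)^{-1}$. For bounded $t=t_u$, this follows from absolute convergence. For large $t$, put $y_0=|\rho-\rho'|$ and take $y\ge y_0$ as the variable. Then
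\[
\Big|\frac{dv}{dy}\Big|=\frac{\sinh y}{\sqrt{(\cosh y-\cosh y_0)(\cosh y+\cosh(\rho+\rho'))}},
\]
which is $\sim(y/(y-y_0))^{1/2}$. Recall that $\varphi_t(y)\lesssim(t\sinh y)^{-1/2}$. For $y\ge1/t$ we also have $\varphi_t(y)=\sum_\pm e^{\pm ity}A_\pm(y)$, where $A_\pm$ and $\min(y,1)A_\pm'$ obey the same bound. The range $y\le y_0+1/t$ therefore contributes $O(1/t)$. One integration by parts gives $O(1/t)$ for the rest, and proves the claim.

Cauchy--Schwarz in $\rho$ and $\rho'$ now bounds the integral over $G$ by $\lessapprox\ell^2(1+|t_u|)^{-1}\|\phi_1\|_2\|\phi_2\|_2$. The integral over $G^-$ is of the same form, with one function conjugated by $(0,1)$. Since $\|\phi\|_2^2\lesssim\ell^3$, we obtain \eqref{Ibound}.
\end{proof}

\subsection{Proof of (\ref{content})}
Let $\sA_r$ be the operator on $L^2(X)$ that averages over balls of radius $r$, and put
\[
\sB_N=\frac1N\sum_{0<|n|\le N}|n|^{1/2}\,T_n\sA_r.
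\]
The next proposition bounds the number of Hecke returns to an arbitrary set of small measure. It is proved in Section \ref{counting}.

\begin{proposition}\label{returns}
Let $0<r\le1$ and $N\ge1$. If $0\le f\le1$ and $\int_Xf\le m$, then
\[
\langle\sB_Nf,f\rangle\lesssim_\e Nm^2+r^{-\e}\big(m+r^{-1}m^{7/4}\big).
\]
\end{proposition}

\begin{lemma}\label{firstmoment}
Let $S\ge1$, and let $F\ge0$ be a smooth function on $X$ with integral $A$. Suppose that its integral over every ball of radius $1/S$ is at most $VS^{-2}$. Then
\[
\frac1S\sum_{S\le t_u\le2S}\Lu|\langle F,u\rangle|^2\lesssim_\e S^\e A\big(VS^{-1}+V^{1/4}A^{3/4}\big).
\]
\end{lemma}

\begin{proof}
Note that $A\lesssim V$. Since $\Lu\ge0$, we may replace the condition on $t_u$ by a smooth weight supported in $(S/2,4S)$. Then \eqref{afe} with $Z=S$ bounds the sum over $u$ by
\[
\sum_{0<|n|\lesssim S^{1+\e}}|n|^{-1/2}\,|\langle T_nP_nF,F\rangle|+O(A^2).
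\]
Here $P_n$ is a spectral multiplier supported on $t\sim S$, with $j$th derivative $O_j(S^{\e-j})$. Its kernel on $X$ is thus $O_j(S^{2+\e}(1+Sd(z,z'))^{-j})$. With $r=S^{\e-1}$, this is at most $O(S^{3\e})$ times the kernel of $\sA_r^3$, plus $O(S^{-100})$. The operators $T_n$ preserve positivity and commute with $\sA_r$. So the sum is
\[
\lesssim S^{4\e}\max_{N\lesssim S^{1+\e}}\langle\sB_N\sA_rF,\sA_rF\rangle+A^2.
\]
As $\sA_rF\lesssim V$, we can apply Proposition \ref{returns} to $f=\sA_rF/(CV)$, with $m\sim A/V\lesssim1$. This gives the lemma.
\end{proof}

\begin{proof}[Proof of \eqref{content}]
Let $Y=\{z\in\cD:\mu^*(z)\ge H\}$. We may assume that $Y\ne\emptyset$, and that $H$ exceeds a large constant. Choose a maximal subset $\mathcal P\subset Y$ subject to
\begin{equation}\label{frostman}
\ell^3\,\#(\mathcal P\cap B(z,r))\le\ell r+r^2\qquad(z\in\BH,\ \ell^2\le r\le1).
\end{equation}
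By maximality, each point of $Y$ lies in a ball for which the left side of \eqref{frostman} is at least half of the right side. The Vitali covering lemma then gives $\cC(Y)\lesssim\ell^3\#\mathcal P$.

By pigeonholing, there are a radius $r\in[\ell^2,1]$ and a subset $\mathcal P'$ with $\#\mathcal P\lessapprox\#\mathcal P'$, such that the average of $\mu$ over $B(z,r)$ is $\gtrsim H$ for each $z\in\mathcal P'$. At each such point, place a nonnegative radial bump of mass $\ell^3$, smooth at scale $r$, supported in $B(z,2r)$, and $\gtrsim\ell^3r^{-2}$ on $B(z,r)$. Let $F$ be the projection to $X$ of their sum, and let $A=\int F=\ell^3\#\mathcal P'\lesssim1$. Then $\langle\mu,F\rangle\gtrsim HA$. As $\int\mu\lesssim1$, this remains true after subtracting from $F$ its mean.

We apply Proposition \ref{mucorr}. The forms with $t_u>\la^\delta\ell^{-2}$ contribute negligibly to the sum over $u$, and those with $|t_u|\le1$ contribute $O(A^2)$. By \eqref{frostman}, the integral of $F$ over any ball of radius $\rho\le1$ is $O(\ell\rho+\rho^2)$. So for $1\le S\le\la^\delta\ell^{-2}$, Lemma \ref{firstmoment} applies with $V\sim\min(\ell S+1,S^2A)$. This satisfies $V/S\lesssim\ell+A^{1/2}$ and $V\lessapprox\ell^{-1}$. We conclude that
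\[
H^2A^2\lessapprox\ell^{-1}A\big(\ell+A^{1/2}+\ell^{-1/4}A^{3/4}\big).
\]
Thus $\cC(Y)\lessapprox A\lessapprox H^{-2}+\ell^{-2}H^{-4}+\ell^{-5}H^{-8}$.
\end{proof}

\subsection{Proof of (\ref{supmu})}
By \eqref{muupper}, it is enough to show that
\begin{equation}\label{masssup}
\fm(z,\la^{\frac4{11}})\lessapprox\la^{\frac9{11}}\qquad(z\in\cD),
\end{equation}
since $\frac9{11}-\frac13=\frac{16}{33}$. Let $M\sim\la^{4/11}$ be an integer. Fix an even $\chi_2\in C_0^\infty(-2,2)$ with values in $[0,1]$ that equals $1$ on $[-1,1]$. For $\chi$ in a bounded subset of $C_0^\infty(\R)$, consider the alternating sum
\[
h_\chi=\sum_k(-1)^k\chi(k/M)|\psi_k|^2.
\]
We first apply Proposition \ref{theta} to $h_\chi$. We then recover $\fm(z,M)$ from the derivatives of $h_\chi$ at $z$.

\begin{lemma}\label{hcorr}
For every smooth $F$ on $X$ of mean zero,
\[
|\langle h_\chi,F\rangle|^2\lessapprox M\sum_u\Lu|\langle F,u\rangle|^2+\la^{-100}\|F\|_2^2.
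\]
\end{lemma}

\begin{proof}
Consider the open set of elements $x=h_z(x_0+i\rho,0)h_z^{-1}$, where $z\in\BH$, $x_0\in\R$ and $\rho>0$. Such an $x$ is the rotation about $z$ through the angle $\pi+\theta=2\arg(x_0+i\rho)$. We have $n(x)=x_0^2+\rho^2$, and $n(x)^{-1/2}dx$ is a constant multiple of $\rho^2\,d\rho\,d\theta\,dz/\cos(\theta/2)$, where $dz$ is hyperbolic area. Let $\omega$ be a smooth radial probability density on $\BH$ of compact support, and put
\[
\Phi(x)=\chi_0(M^2(\rho-1))\,\omega(z)\cos(\theta/2)\,\hat\chi(M\theta)\,\chi_2(\la^{-\delta}M\theta).
\]
The sum over $k$ in \eqref{kernel} does not depend on the orthonormal basis. For each $z$ we compute it in the basis $\pi(h_z)e_k$, on which $x$ acts by $(-1)^ke^{ik\theta}$. Fourier inversion in $\theta$ then gives
\[
\cK_\Phi=CM^{-3}(h_\chi+h')*\omega,
\]
where $C\sim1$, and $h'$ is negligible and independent of $\omega$.

As before, expand $\Phi$ in a Fourier series in $x_0$. At the cost of a factor $\la^{O(\delta)}$, Proposition \ref{theta} applies with $\eta\lessapprox M^{-1}$, $|J|\lessapprox M^{-2}$ and $\phi=a(M^2(\rho-1))\omega(z)$, where $a$ is bounded and supported in $(1,2)$. For such $\phi$ the integral over $G^-$ vanishes, since $G^-$ exchanges the two halves of the cone $n(\xi)>0$. The integral over $G$ is $O(M^{-2})$ times $|\int\omega\varphi_{t_u}|^2\le1$. Hence
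\[
|\langle\cK_\Phi,F\rangle|^2\lessapprox M^{-5}\sum_u\Lu|\langle F,u\rangle|^2,
\]
uniformly in $\omega$. Let $\omega$ tend to the point mass at $o$.
\end{proof}

We call a differential operator \emph{admissible} if it has the form
\[
\sD=\sum_{m=0}^{4M}\epsilon_m\,(2i\la)^{-m}E^m,
\]
where the $\epsilon_m$ are the Fourier coefficients of a function on the circle bounded by $1$.

\begin{lemma}\label{recover}
Let $z=go$. Then
\[
\fm(z,M)\lesssim\sup_{\chi,\sD}|\sD h_\chi(g)|+M^{-1/2}\fm(z,7M),
\]
where $\sD$ is admissible and $\chi$ runs over a fixed bounded subset of $C_0^\infty(-3,3)$.
\end{lemma}

\begin{proof}
Let $s=\frac12+i\la$ and $(s)_k=\Gamma(s+k)/\Gamma(s)$. Put $p_k=(s)_k(i\la)^{-k}$ and $a_k=p_k\psi_k$. By \eqref{raising}, $Ea_k=i\la a_{k+1}$ for all $k\in\Z$. Since $\psi$ is real, $\overline{E^k\psi}=\bar E^k\psi$. That is, $\overline{(s)_k\psi_k}=(s)_k\psi_{-k}$ for $k\ge0$. It follows that, for all $k$,
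\begin{equation}\label{reality}
a_{-k}=(-1)^k|p_k|^{-2}\bar a_k,\qquad a_ka_{-k}=(-1)^k|\psi_k|^2.
\end{equation}
For $|k|\lesssim M$ we have $|p_k|=1+O(M^3\la^{-2})=1+O(M^{-1})$. By \eqref{reality} and the Leibniz rule,
\begin{equation}\label{leibniz}
(2i\la)^{-m}E^mh_\chi=\sum_k\Big(2^{-m}\sum_{j=0}^m\binom mj\chi\Big(\frac{k-j}M\Big)\Big)a_ka_{m-k}.
\end{equation}
Let $0\le m\le4M$. The binomial distribution has mean $m/2$ and variance $m/4$, so the inner expression is $\chi((k-m/2)/M)+O(M^{-1})$. It vanishes unless $|k|,|m-k|\le7M$. From now on we evaluate all functions at $g$. With $\mathcal E=M^{-1}\fm(z,7M)$, we get
\begin{equation}\label{approx}
(2i\la)^{-m}E^mh_\chi=\sum_k\chi\Big(\frac{k-m/2}M\Big)a_ka_{m-k}+O(\mathcal E).
\end{equation}

Put $A=\sum_k\chi_2(k/M)a_ke_k$ and write $A^2=\sum_{|m|\le4M}B_me_m$. By \eqref{reality}, $B_{-m}=(-1)^m\bar B_m+O(\mathcal E)$. An error $O(\mathcal E)$ in each of $O(M)$ Fourier coefficients has $L^1$-norm $O(M^{1/2}\mathcal E)$. Therefore
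\[
\fm(z,M)\lesssim\|A\|_2^2=\|A^2\|_1\lesssim\Big\|\sum_{m=0}^{4M}B_me_m\Big\|_1+M^{1/2}\mathcal E.
\]
A Fourier expansion in $y'\in[-5,5]$ gives
\[
\chi_2(y'/2+y)\chi_2(y'/2-y)=\sum_{j\in\Z}(1+j^2)^{-1}\chi^{[j]}(y)\,e(jy'/10),
\]
with the $\chi^{[j]}$ bounded in $C_0^\infty(-3,3)$. Insert this in $B_m$, with $y=(k-m/2)/M$ and $y'=m/M$. The factor $e(jm/10M)$ is a rotation of the circle and does not affect the $L^1$-norm. The lemma now follows from \eqref{approx} and the duality of $L^1$ and $L^\infty$.
\end{proof}

We also need the following bound in a short spectral interval. It is proved in Section \ref{counting}.

\begin{proposition}\label{short}
Let $M\sim\la^{4/11}$ and $b=M^2\la^{-1-\delta}$. If $go\in\cD$ and $\sD$ is admissible, then
\[
\sum_{|t_u-2\la|\le1/b}\Lu\,|\sD u(g)|^2\lessapprox\la/b.
\]
\end{proposition}

\begin{proof}[Proof of \eqref{masssup}]
For a finitely supported sequence $c_k$, \eqref{raising} gives
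\[
\Delta\sum_kc_k|\psi_k|^2=\sum_k\Big(|s+k|^2(c_{k+1}-c_k)+|s+k-1|^2(c_{k-1}-c_k)\Big)|\psi_k|^2.
\]
Take $c_k=(-1)^k\chi(k/M)$. Since $|s+k|^2=\la^2+(k+\frac12)^2$ and $M^2\le\la$, we find
\[
(\Delta+4\la^2)h_\chi=(\la/M)^2h_{\tilde\chi},
\]
where $\tilde\chi$ again lies in a bounded subset of $C_0^\infty(\R)$. We iterate this identity and apply $\sD$, which commutes with the Casimir operator. By \eqref{leibniz} and \eqref{crude}, $\|\sD h_{\tilde\chi}\|_\infty\lesssim\la^5$. Hence the spectral components of $\sD h_\chi$ outside the interval $|t-2\la|\le1/b$ have negligible total $L^2$-norm, also after applying a fixed power of the Casimir operator. Their weights are $O(M)$, so their sum is negligible pointwise by the Sobolev inequality.

Thus $\sD h_\chi(g)$ differs negligibly from $\langle h_\chi,F\rangle$, where
\[
F=\sum_{|t_u-2\la|\le1/b}\overline{\sD u(g)}\,u.
\]
Here $\|F\|_2\lesssim\la^5$, by \eqref{raising} and the analogue of \eqref{crude} for $u$. Lemma \ref{hcorr} and Proposition \ref{short} give $|\sD h_\chi(g)|^2\lessapprox M\la/b\lessapprox\la^{18/11}$. So by Lemma \ref{recover},
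\[
\fm(z,M)\lessapprox\la^{9/11}+M^{-1/2}\fm(z,7M)
\]
whenever $M\sim\la^{4/11}$. Apply this thirty times, and use \eqref{crude} for the last term. This proves \eqref{masssup}, and with it \eqref{supmu}.
\end{proof}

\section{Counting}\label{counting}

\subsection{Proof of Proposition \ref{returns}}
Let $z=go$ and $z'=g'o$ lie in $\cD$. If $\gamma\in R\setminus\{0\}$ and $g^{-1}\gamma g'=(\alpha,\beta)$, then
\begin{equation}\label{distance}
\sinh\big(\tfrac12d(z,\gamma z')\big)=\min(|\alpha|,|\beta|)\,|n(\gamma)|^{-1/2}.
\end{equation}
Let $\kappa_1^\pm\le\dots\le\kappa_4^\pm$ be the successive minima of the lattice $g^{-1}Rg'$ with respect to the bodies
\[
\mathcal B^+=\{|\alpha|\le1,\ |\beta|\le r\},\qquad\mathcal B^-=\{|\alpha|\le r,\ |\beta|\le1\}.
\]
Put $\kappa=\kappa(z,z')=\min(\kappa_1^+,\kappa_1^-)$. Minkowski's second theorem gives $\kappa_1^\pm\kappa_2^\pm\kappa_3^\pm\kappa_4^\pm\sim r^{-2}$. Since $D$ is a division algebra, it follows that $1\le\kappa\lesssim r^{-1/2}$.

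With respect to the form $n$, our lattice is commensurable with its dual, with bounded indices. The polar body of $\mathcal B^\pm$ is comparable to $r^{-1}\mathcal B^\mp$. Mahler's transference theorem \cite[Chapter VIII]{Cas59} therefore gives $\kappa_4^\pm\cdot r\kappa_1^\mp\lesssim1$, so that $\kappa_1^\pm\kappa_2^\pm\kappa_3^\pm\gtrsim\kappa/r$. By \eqref{distance}, the $\gamma$ with $0<|n(\gamma)|\le N$ and $d(z,\gamma z')\le r$ give points of $C\sqrt N\mathcal B^\pm$. There are none unless $\sqrt N\gtrsim\kappa$, and in that case their number is
\[
\lesssim\frac N{\kappa^2}+\frac{N^{3/2}r}\kappa+N^2r^2\lesssim\frac N{\kappa^2}+N^2r^2.
\]
The kernel of $\sB_N$ is comparable to this number divided by $Nr^2$.

Let $\mathcal F$ be the set of $f$ with $0\le f\le1$ and $\int_Xf\le m$. It is preserved by every $\sA_\rho$. Define
\[
\Lambda_N=\sup_{f_1,f_2\in\mathcal F}\frac{\langle\sB_Nf_1,f_2\rangle}m,\qquad\Lambda=\sup_{f_1,f_2\in\mathcal F}\frac1m\iint\frac{f_1(z')f_2(z)}{r^2\kappa(z,z')^2}\,dz\,dz'.
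\]
Both are finite, and we have just shown that
\begin{equation}\label{LamN}
\Lambda_N\lesssim Nm+\Lambda\qquad(N\ge1).
\end{equation}
It remains to prove $\Lambda\lesssim r^{-\e}(1+r^{-1}m^{3/4})$. We do this by bounding $\Lambda$ in terms of $\Lambda^{1/2}$.

By \eqref{hecke} and the divisor bound, the kernel of $\sB_N^2$ is at most $O(N^\e)$ times that of $\sum_{j\le N}j^{-1}\sB_{N^2/j^2}\sA_r$. Cauchy--Schwarz gives $\langle\sB_Nf_1,f_2\rangle^2\le m\langle\sB_N^2f_1,f_1\rangle$. So \eqref{LamN} yields
\begin{equation}\label{square}
\Lambda_N^2\lesssim N^\e(N^2m+\Lambda).
\end{equation}

Now take $\gamma$ attaining the minimum $\kappa$. Then $|n(\gamma)|\le\kappa^2$, and \eqref{distance} gives $|n(\gamma)|\,d(z,\gamma z')^2\lesssim r^2\kappa^2$. Hence
\[
\frac1{r^2\kappa(z,z')^2}\lesssim\sum_{N,\rho}\frac{\mathbf 1_{N,\rho}(z,z')}{N\rho^2},
\]
where the sum is over dyadic $1\le N\lesssim1/r$ and $r\le\rho\lesssim1$. Here $\mathbf 1_{N,\rho}$ indicates that some $\gamma$ has $0<|n(\gamma)|\le N$ and $d(z,\gamma z')\le\rho$. Each term is at most $1/(Nr^2)$. It is also bounded by a constant times the kernel of $\sB_N\sA_{2\rho}$. Using \eqref{square}, we obtain
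\[
\Lambda\lesssim r^{-\e}\max_N\min\Big(\frac m{Nr^2},\ Nm^{1/2}+\Lambda^{1/2}\Big)\le r^{-\e}\big(r^{-1}m^{3/4}+\Lambda^{1/2}\big).
\]
This gives the required bound for $\Lambda$. \qed

\subsection{Proof of Proposition \ref{short}}
Put $w=M/\la$. The parameters have sizes
\begin{equation}\label{sizes}
M\sim\la^{\frac4{11}},\qquad b\sim\la^{-\frac3{11}-\delta},\qquad w\sim\la^{-\frac7{11}}.
\end{equation}

\subsubsection{Pretrace formula}
By \eqref{raising},
\[
v_t:=\pi_t(\sD)e_0=\sum_{m=0}^{4M}\epsilon_m\,q_m(t)\,e_m,\qquad q_m(t)=\frac{(\frac12+it)_m}{(2i\la)^m}.
\]
Write $y=b(t-2\la)$. For all real $t$ we have $|q_m(t)|\lesssim(1+|y|/(\la b))^{4M}$, because $M^2\le\la$. If $|y|\le\la^\delta$, then $q_{m+1}/q_m=1+O(M^{-1})$, so $q_m(t)$ has bounded variation in $m$. The partial sums of $\sum_{m\ge0}\epsilon_me_m$ are $O(\log\la)$ in our range. Partial summation and Bernstein's inequality thus give
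\begin{equation}\label{vt}
\|\partial_\theta^jv_t\|_\infty\lesssim_jM^j\log\la\qquad(|y|\le\la^\delta).
\end{equation}

Fix a Schwartz function $\omega_0\ge0$, with $\omega_0\ge1$ on $[-1,1]$ and $\hat\omega_0$ compactly supported. Put
\[
\omega(t)=\omega_0(y)\Big(\frac{\sin(y/8M)}{y/8M}\Big)^{8M}.
\]
Then $\omega\ge0$, $\omega\gtrsim1$ for $|y|\le1$, and $\hat\omega$ is supported in $[-Cb,Cb]$. The second factor absorbs the growth of $q_m$. Indeed, $|\frac{\sin x}x|(1+c|x|)\le1+O(c^2)$ for small $c>0$, and $c=8M/(\la b)\le M^{-1/2}$. So $\omega(t)|q_m(t)|^2\lesssim\omega_0(y)$. Consequently the range $|y|>\la^\delta$ is negligible in the sums and integrals below, and so are the finitely many nonreal spectral parameters.

It suffices to bound $\sum_u\omega(t_u)\Lu|\sD u(g)|^2$. Apply \eqref{afe} with $S=\la$, $\e=\delta$ and $Z=\la^{12/11}$. Replace each $W_n(t)$ by its Taylor polynomial at $2\la$, of large fixed degree. Write $\widetilde W_n(t)$ for the resulting weight of $\la_u(n)|n|^{-1/2}$ in either sum. The even part of $\omega\widetilde W_n$ is of Paley--Wiener type, so we may use it in the pretrace formula for $T_n$. Apply $\sD$ to one variable of that formula and $\bar\sD$ to the other. Up to an error $O(1)$, each of the two sums in \eqref{afe} contributes a constant multiple of
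\[
\sum_{\gamma\in R\setminus\{0\}}\frac1{|n(\gamma)|}\int_\R\omega(t)\widetilde W_{n(\gamma)}(t)\,\langle\pi_t(g^{-1}\gamma g)v_t,v_t\rangle\,t\tanh(\pi t)\,dt.
\]
Write $g^{-1}\gamma g=(\alpha,\beta)$ and $\tau=\min(|\beta/\alpha|,|\alpha/\beta|)$. By the support of $\hat\omega$, the integral vanishes unless $\tau\le C'b$. We may thus insert the factor $\chi_2(\tau/C'b)$. As $\int\omega(t)|t|\,dt\lesssim\la/b$, it remains to prove that
\begin{equation}\label{goal}
\sum_{\gamma}\frac{\widetilde W_{n(\gamma)}(t)}{|n(\gamma)|}\,\chi_2\Big(\frac\tau{C'b}\Big)\langle\pi_t(g^{-1}\gamma g)v_t,v_t\rangle\lessapprox1
\end{equation}
for each fixed $t$ with $|y|\le\la^\delta$.

\subsubsection{The short sums}
Decompose \eqref{goal} smoothly into dyadic pieces $|n(\gamma)|^{1/2}\sim U$ and $\tau\sim r$, where $w\le r\lesssim b$. The piece $r=w$ includes all $\tau\lesssim w$. If $n(\gamma)>0$, then \eqref{model} shows that the matrix coefficient equals
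\begin{equation}\label{coefficient}
\int\Big(\frac{1-\tau^2}{|1+\tau e^{-i\theta}|^2}\Big)^{\frac12+it}v_t\big(\theta+\arg(\alpha/\beta)+2\arg(1+\tau e^{-i\theta})\big)\,\overline{v_t(\theta-\arg(\alpha\beta))}\,\frac{d\theta}{2\pi}.
\end{equation}
For $r>w$, the phase has $\theta$-derivative of size $\la r|\sin\theta|$, and higher derivatives $O(\la r)=O(M^2)$. By \eqref{vt} and integration by parts, we may restrict $\theta$ to the set
\begin{equation}\label{arcs}
|\sin\theta|\le\la^\delta w/r.
\end{equation}
The cutoff can be chosen independent of $\gamma$, and smooth at scale $w/r\ge1/M$. In particular, the matrix coefficient is $\lessapprox w/r$ on every piece. The same bound holds when $n(\gamma)<0$, because $(\alpha,\beta)=(\beta,\alpha)(0,1)$ and $(0,1)$ acts by $v(\theta)\mapsto v(-\theta)$.

The lattices $g^{-1}Rg$ are uniformly discrete, so a piece contains $O(U^2(1+rU)^2)$ terms. Its contribution to \eqref{goal} is therefore
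\[
\lessapprox\frac wr(1+rU)^2\lesssim1+U^2bw.
\]
This is $\lessapprox1$ if $rU\le1$. By \eqref{sizes}, it is also $\lessapprox1$ for the second sum of \eqref{afe}, in which $U^2\lessapprox\la^{10/11}$.

\subsubsection{Cancellation in the long sum}
We are left with the first sum of \eqref{afe}, in the range $1/r\le U\lesssim\la^{6/11}$. Here $n(\gamma)>0$, and the weight $W(n(\gamma)/Z)$ is smooth in $\gamma$. Also $w/r\lesssim\la^{-1/11}$, so $|\cos\theta|\sim1$ on \eqref{arcs}.

Fix such a $\theta$ in \eqref{coefficient}, and fix the class of $\gamma$ in $R/\Z$. There are $O(r^2U^3)$ classes. Within a class, $\beta$ and $x_1=\Im\alpha$ are fixed, while $x_0=\Re\alpha$ runs over a coset of $\Z$. We must estimate $U^{-2}\sum_{x_0}a(x_0)e(f(x_0))$, where $a$ is supported on $|\alpha|\sim U$ and $a^{(j)}\lesssim_j(M/U)^j\log^2\la$. The phase is
\[
f(x_0)=\frac t{2\pi}\log\frac{1-\tau^2}{|1+\tau e^{-i\theta}|^2}=-\frac t\pi\,\tau\,(\cos\theta+O(\tau)),\qquad\tau=\frac{|\beta|}{|\alpha|},
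\]
with an error term analytic in $\tau$. The second and third derivatives of $|\alpha|^{-1}$ in $x_0$ are $(2x_0^2-x_1^2)|\alpha|^{-5}$ and $x_0(9x_1^2-6x_0^2)|\alpha|^{-7}$. They have no common zero. Therefore
\begin{equation}\label{phase}
f^{(j)}\lesssim_j\la rU^{-j},\qquad U^2|f''|+U^3|f'''|\gtrsim\la r.
\end{equation}
We claim that
\begin{equation}\label{vdc}
\sum_{x_0}a(x_0)e(f(x_0))\lessapprox M+U(w/r)^{1/2}.
\end{equation}

This is trivial if $U\le M$. Otherwise apply Poisson summation. Since $f^{(j)}\lesssim(M/U)^j$ for $j\ge2$, integration by parts bounds the sum by $\lessapprox1+|\Omega|$. Here $\Omega$ is the set of $x_0$, with $|\alpha|\sim U$, at which $f'$ lies within $\la^\delta M/U$ of an integer. By \eqref{phase}, the set where $|f''|\le\sigma\la rU^{-2}$ has measure $O(\sigma U)$. We use this with $\sigma=(w/r)^{1/2}$. For larger dyadic $\sigma\lesssim1$, the set where $|f''|\sim\sigma\la rU^{-2}$ lies in $O(1)$ intervals of length $O(\sigma U)$ on which $f''$ has this size. On these, $f'$ comes within $\la^\delta M/U$ of $\lessapprox1+\sigma^2\la r/U$ integers. Each integer accounts for a set of measure $\lessapprox Uw/(\sigma r)$. So this part of $\Omega$ has measure $\lessapprox Uw/(\sigma r)+\sigma M$. Summing over $\sigma$ proves \eqref{vdc}.

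Finally, we integrate over \eqref{arcs} and sum over the classes. The piece contributes
\[
\lessapprox\frac wr\cdot r^2U^3\cdot U^{-2}\big(M+U(w/r)^{1/2}\big)\lesssim wbMU+w^{3/2}b^{1/2}U^2.
\]
By \eqref{sizes}, both terms are $O(1)$ for $U\lesssim\la^{6/11}$. This proves \eqref{goal}. \qed

\end{document}
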